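# Square functions with rough kernels: necessary and sufficient conditions and the sharp $A_2$ bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all integrable kernels whose Littlewood–Paley square function is of weak type $(1,1)$ for every $A_1$ weight. The criterion involves only size and cancellation, and it implies boundedness on $L^p_w$ for $1<p<\infty$, $w\in A_p$. If the size condition holds uniformly in the direction, the norm on $L^2_w$ is $O([w]_{A_2}^{3/2})$, which is best possible for $n\ge2$. As an application, $3/2$ is also the sharp exponent for rough homogeneous singular integrals, for which a linear bound had been conjectured.

## 1. Introduction

For $\psi\in L^1(\mathbf R^n)$ put $\psi_t(x)=t^{-n}\psi(x/t)$ and
$$S_\psi f(x)=\Big(\int_0^\infty|\psi_t*f(x)|^2\,\frac{dt}t\Big)^{1/2}.$$
Let $H_\psi(x)=\sup_{|y|\ge|x|}|\psi(y)|$. Sato [17, Theorem 1] proved that $S_\psi$ is bounded on $L^p_w$ for all $1<p<\infty$ and $w\in A_p$ if $\int\psi=0$ and, for some $\epsilon>0$ and $u>1$,
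$$\int_{|x|>1}|\psi(x)||x|^\epsilon dx<\infty,\qquad \int_{|x|<1}|\psi|^u<\infty,\qquad H_\psi\in L^1.\tag{1.1}$$
Further sufficient conditions for strong type estimates are found in [2], [3], [5], [18]. Fan and Sato [4], [6] obtained weak type $(1,1)$ estimates for Marcinkiewicz integrals and certain other rough square functions.

Our first aim is a condition that is also necessary. It is expressed by
$$\Omega_\psi(\theta)=\Big(\int_0^\infty|r^n\psi(r\theta)|^2\frac{dr}r\Big)^{1/2}\quad(\theta\in S^{n-1}),\qquad \Gamma(\psi)=\Big(\int_0^\infty\Big|\int_{|x|<r}\psi\Big|^2\frac{dr}r\Big)^{1/2}.$$
Norm inequalities are understood for bounded, compactly supported $f$.

**Theorem 1.** *For $\psi\in L^1(\mathbf R^n)$ the following are equivalent:*

1. *$S_\psi$ is bounded from $L^1_w$ to $L^{1,\infty}_w$ for every $w\in A_1$;*
2. *$\Gamma(\psi)<\infty$, and $\Omega_\psi\in L^q(S^{n-1})$ for every $q<\infty$.*

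*When they hold, $S_\psi$ is bounded on $L^p_w$ for all $1<p<\infty$ and $w\in A_p$.*

There is also a version for a single exponent $q$.

**Theorem 2.** *Let $\psi\in L^1$ and $\Omega_\psi\in L^q(S^{n-1})$, $1<q<\infty$. If $\Gamma(\psi)<\infty$, then $S_\psi$ is bounded*

1. *on $L^p_w$, if $q'<p<\infty$ and $w\in A_{p/q'}$;*
2. *on $L^p_w$, if $1<p<q$ and $w^{1-p'}\in A_{p'/q'}$;*
3. *from $L^1_w$ to $L_w^{1,\infty}$, if $w^{q'}\in A_1$.*

*If $\Gamma(\psi)=\infty$, then $S_\psi f(x)=\infty$ whenever $f\in C_c^1$ and $f(x)\ne0$.*

**Example 1.** Write $x'=x/|x|$. Let $|\psi(x)|\le h(|x|)\Omega(x')$, with $h$ non-increasing and $h(|x|)$ integrable. Then $r^nh(r)$ is bounded and lies in $L^1(dr/r)$, so $\Omega_\psi\le c\Omega$. In particular $\Omega_\psi\le c_n\|H_\psi\|_1$. If instead $\psi\in L^q$, $q\geq2$, has compact support, Hölder's inequality gives $\Omega_\psi\in L^q$. Finally, $\int\psi=0$ and the first two conditions in (1.1) give $|\int_{|x|<r}\psi|\le c\min(r^{n/u'},r^{-\epsilon})$. Thus Theorem 2 contains all three theorems of [17].

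**Example 2.** Let $\int\psi=0$ and $|\psi(x)|\le c(1+|x|)^{-n}\log^{-\alpha}(2+|x|)$. Theorem 1 applies if $\alpha>3/2$. If $\alpha=3/2$ and $\psi$ equals this majorant for large $|x|$, then $\Gamma(\psi)=\infty$.

Our second aim is to find how the norm depends on $[w]_{A_2}=\sup_Q\langle w\rangle_Q\langle w^{-1}\rangle_Q$, where $\langle\cdot\rangle_Q$ is the average over a cube. For smooth kernels the dependence is linear (Lerner [13]). For Marcinkiewicz integrals with bounded angular part, Hu and Qu [8] obtained a quadratic bound.

**Theorem 3.** *For $\psi\in L^1$ and $w\in A_2$,*
$$\|S_\psi f\|_{L^2_w}\le c_n\big(\|\Omega_\psi\|_\infty+\Gamma(\psi)\big)[w]_{A_2}^{3/2}\|f\|_{L^2_w}.$$
*If $n\ge2$, the factor $[w]_{A_2}^{3/2}$ cannot be replaced by $o([w]_{A_2}^{3/2})$.*

An integrable radial majorant permits a smaller exponent.

**Theorem 4.** *For $\psi\in L^1$ and $w\in A_2$,*
$$\|S_\psi f\|_{L^2_w}\le c_n\big(\|H_\psi\|_1+\Gamma(\psi)\big)[w]_{A_2}^{5/4}\|f\|_{L^2_w}.$$
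*If $n=1$, this holds with the exponent $1$, which is best possible.*

We do not know whether $5/4$ is optimal for $n\ge2$, and we do not determine the best exponents for $p\neq2$.

The upper bounds rest on two facts about vector-valued singular integrals. Let $\nu$ be a $\sigma$-finite Borel measure on $\mathbf R$ and let $\mathcal H=L^2(\nu)$, with norm $|\cdot|$ and bilinear product $f\cdot g=\int fg\,d\nu$. Consider an $\mathcal H$-valued kernel
$$K(x,\tau)=|x|^{-n+i\tau}a(x',\tau),\qquad \Omega_K(\theta)=|a(\theta,\cdot)|.\tag{1.2}$$
Let $T:L^2\to L^2(\mathcal H)$ be a bounded linear operator such that $Tf=K*f$ off the support of $f$ whenever that support is compact.

**Proposition 1.** *If $\Omega_K\in L^q$, $1<q<\infty$, then $T$ satisfies (1)–(3) of Theorem 2.*

**Proposition 2.** *$\|Tf\|_{L^2_w}\le c_n(\|\Omega_K\|_\infty+\|T\|_{L^2\to L^2})[w]_{A_2}^{3/2}\|f\|_{L^2_w}$.*

Proposition 2 covers the rough singular integrals $T_\Omega$ with $\Omega\in L^\infty$. For these, Hytönen, Roncal and Tapiola [10] proved a quadratic bound and conjectured a linear one; see also [1], [14]. To our knowledge the quadratic bound had not been improved. Corollary 2 shows that the correct exponent is $3/2$.

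The propositions are proved in §§2–3 and the theorems in §§4–5. Applications are given in §6.

Several ideas are borrowed. Lemma 1 is a dual form of Seeger's microlocal estimate [19], proved in a way that is uniform in $\tau$. Its maximal operator is akin to that of Lerner and Ombrosi [15]. Lemma 4 adapts the testing argument of Nazarov, Treil and Volberg [16]. Sorting cubes by their $A_2$ ratio comes from [12], and the final summation in §3 follows [10].

## 2. Proof of Proposition 1

Let $M$ be the Hardy–Littlewood maximal operator and $M_rf=M(|f|^r)^{1/r}$. We write
$$\operatorname{osc}_EF=\sup_{x,y\in E}|F(x)-F(y)|,\qquad (f,g)=\int f\cdot g\,dx,\qquad \hat f(\xi)=\int f(x)e^{-i\langle x,\xi\rangle}dx .$$
Kernels act both on scalar functions and, through the product of $\mathcal H$, on $\mathcal H$-valued functions. Note that $\tilde K(x)=K(-x)$ is again of the form (1.2).

Fix a smooth $\phi\geq0$ supported in $\{1/4\le|x|\le1\}$ with $\sum_k\phi(2^{-k}x)=1$ for $x\neq0$, and put $K_k=\phi(2^{-k}\cdot)K$. Fix also $\beta\in C_c^\infty((-1,1)^n)$ with $\beta\ge0$ and $\sum_{m\in\mathbf Z^n}\beta(x-m)=1$.

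Let $\mathcal L_k$ be the set of scalar functions bounded by $1$ with Lipschitz constant at most $2^{-k}$. For integers $s\ge0$ define
$$N_sf(x)=\sup_{k\in\mathbf Z}\ \sup_{\omega\in\mathcal L_k}\operatorname{osc}_{B(x,2^{k-s})}K_k*(\omega f).$$
Hölder's inequality gives
$$N_sf(x)\le2\sup_k\sup_{B(x,2^k)}|K_k|*|f|\lesssim\|\Omega_K\|_qM_{q'}f(x)\qquad(1<q\le\infty).\tag{2.1}$$

**Lemma 1.** *There is $\epsilon>0$ such that $\|N_sf\|_2\le c_n2^{-\epsilon s}\|\Omega_K\|_\infty\|f\|_2$, for scalar and for $\mathcal H$-valued $f$.*

*Proof.* We may assume that $\|\Omega_K\|_\infty=1$ and that $s$ is large. First let $f$ be $\mathcal H$-valued. Put $\rho=2^{-s/3}$ and $Z=\rho\mathbf Z^n\cap B(0,2)$. Then $K_k=\sum_{z\in Z}K_{k,z}$, where
$$K_{k,z}=\chi_{k,z}K,\qquad\chi_{k,z}(x)=\phi(2^{-k}x)\beta\big((2^{-k}x-z)/\rho\big).$$
Take a Schwartz function $\varphi$ with $\hat\varphi=1$ for $|\xi|\le1$ and $\hat\varphi=0$ for $|\xi|\ge2$. Put $f_k=f-\varphi_{\rho^22^k}*f$.

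On $B(x,2^k)$ the function $K_k*(\omega(f-f_k))$ has Lipschitz constant $\lesssim\rho^{-2}2^{-k}MMf(x)$. In $K_{k,z}*(\omega f_k)(y)$ we may replace $\omega$ by the constant $\omega(y-2^kz)$, with error $O(\rho\,|K_{k,z}|*|f_k|(y))$. Hence
$$N_sf(x)\lesssim\rho MMf(x)+\sum_{z\in Z}\sup_k\sup_{|y-x|<\rho2^k}|K_{k,z}*f_k(y)|.\tag{2.2}$$

By homogeneity, $\operatorname{div}(xK)=i\tau K$ in the sense of distributions away from $0$. Therefore
$$\big(2^k\langle z,\nabla\rangle-i\tau\big)K_{k,z}=\rho^{-1}L^0+\rho2^k\sum_{j=1}^n\partial_jL^j,$$
where $L^0=\rho\langle x,\nabla\chi_{k,z}\rangle K$ and $L^j=\rho^{-1}(z_j-2^{-k}x_j)K_{k,z}$. Take Fourier transforms and add $\rho2^k|\xi|\hat K_{k,z}$ to both sides. This gives
$$\hat K_{k,z}=\mu_{k,z}\Big(\hat K_{k,z}+\frac{\hat L^0}{\rho^22^k|\xi|}+i\sum_j\xi_j'\hat L^j\Big),$$
where
$$\mu_{k,z}=\big(1+i\rho^{-1}(\langle z,\xi'\rangle-b_k)\big)^{-1},\qquad b_k=\frac\tau{2^k|\xi|}.$$
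So $K_{k,z}*f_k$ is a sum of $n+2$ terms $L*g_{k,z}$ with
$$|L|\lesssim2^{-kn}\chi_{B(2^kz,\sqrt n\rho2^k)},\qquad \hat g_{k,z}=\mu_{k,z}\,\Phi(\rho^22^k\xi)\,\hat g.$$
Here $\pm g$ is $f$ or a Riesz transform of $f$, and $\Phi$ is $1-\hat\varphi$ or $(1-\hat\varphi)/|\xi|$. The latter function equals $\sum_{j\ge0}2^{-j}\Psi(2^{-j}\xi)$ for some $\Psi\in C_c^\infty$. Thus in both cases $\sup_{t>0}|\Phi(tD)h|\lesssim Mh$.

Put $G_z=\sup_k|g_{k,z}|$. We claim that
$$\sum_z\|G_z\|_2^2\lesssim s\rho^{1-n}\|f\|_2^2.\tag{2.3}$$
It suffices to prove this for each fixed $\tau$. Let $\mu_z=(1+i\rho^{-1}\langle z,\xi'\rangle)^{-1}$ and write
$$\mu_{k,z}=\big(1-\hat\varphi(2^k\xi/|\tau|)\big)\mu_z+r_{k,z},$$
the first factor being $1$ if $\tau=0$. A slab of width $\rho$ contains $O(\rho^{1-n})$ points of $Z$, so
$$\sum_z\big(|\mu_z|^2+|\mu_{k,z}|^2\big)\lesssim\rho^{1-n}.$$
If $|b_k|\le\rho$, then $|r_{k,z}|\le\rho^{-1}|b_k||\mu_z|$. If $|b_k|\ge4$, then $|r_{k,z}|\le2\rho/|b_k|$. Only $O(s)$ values of $k$ remain, so $\sum_{k,z}|r_{k,z}|^2\lesssim s\rho^{1-n}$.

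For the terms $r_{k,z}$ we replace the supremum in $k$ by a square sum. The other terms contribute at most $cMM(\mu_z(D)g)$ to $G_z$. Plancherel's theorem now gives (2.3).

Choose a Schwartz function $\zeta\ge0$ with $\zeta\ge1$ on $B(0,\sqrt n+1)$. For $|y-x|<\rho2^k$,
$$|L*g_{k,z}(y)|\lesssim\rho^n\,\zeta_{\rho2^k}*G_z(x-2^kz).$$
Since $\sum_k|e^{-i2^k\langle z,\xi\rangle}\hat\zeta(\rho2^k\xi)-\hat\zeta(2^k\xi)|^2\lesssim s$, the supremum in $k$ of the right side has $L^2$ norm $\lesssim\rho^ns^{1/2}\|G_z\|_2$. As $\#Z\lesssim\rho^{-n}$, (2.2) and (2.3) yield
$$\|N_sf\|_2\lesssim s\rho^{1/2}\|f\|_2\lesssim2^{-s/7}\|f\|_2.$$

Now let $f$ be scalar. Let $N_s^{\tau,b}$ be the operator belonging to the scalar kernel $|x|^{-n+i\tau}b(x')$. Apply what we have proved with $\nu$ the point mass at $\tau$, and interpolate with $L^\infty$. The norm of $N_s^{\tau,b}$ on $L^4$ is then $\lesssim2^{-s/14}\|b\|_\infty$.

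If $\|b\|_2=1$, cut $b$ at height $2^{s/28}$. The upper part has $L^{3/2}$ norm at most $2^{-s/84}$, and (2.1) applies to it. So the norm on $L^4$ is also $\lesssim2^{-s/84}\|b\|_2$.

Since $(N_sf)^2\le\int(N_s^{\tau,a(\cdot,\tau)}f)^2d\nu(\tau)$, Minkowski's inequality gives $\|N_sf\|_4\lesssim2^{-s/84}\|\Omega_K\|_2\|f\|_4$. Interpolation with the $L^{4/3}$ bound from (2.1) finishes the proof. ∎

**Lemma 2.** *If $\Omega_K\in L^q$, $p>q'$ and $w\in A_{p/q'}$, then $N_*=\sum_{s\ge0}N_s$ is bounded on $L^p_w$.*

*Proof.* Suppose first that $\Omega_K\le1$. By Lemma 1 and (2.1), the norm of $N_s$ on $L^p$ decays geometrically. For small $\gamma>0$, its norm on $L^p(w^{1+\gamma})$ is bounded. Linearizing and interpolating with change of measure, we get the bound $c2^{-\epsilon s}$ on $L^p_w$, with $\epsilon=\epsilon(n,p,w)>0$.

In general, choose $q_1<q$ with $w\in A_{p/q_1'}$, and split $a$ according as $\Omega_K\le2^{\epsilon s/2}$ or not. The first part contributes $c2^{-\epsilon s/2}$. The $L^{q_1}$ norm of the second decays geometrically in $s$, and (2.1) applies. ∎

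We turn to Proposition 1. Let $U$ be $T$ or its adjoint with respect to $(\cdot,\cdot)$, and denote the kernel of $U$ by $K$.

*Step 1. Suppose that $w\in A_1$, $1<p<q$, $w^{1-p'}\in A_{p'/q'}$, and that $U$ is bounded on some $L^r_w$, $1<r<\infty$. Then $U:L^1_w\to L^{1,\infty}_w$.*

Let $f=g+b$, $b=\sum b_P$, be the Calderón–Zygmund decomposition at height $\lambda$. Put $E=\bigcup P$ and $E^*=\bigcup c_nP$, with $c_n$ large. As usual, $w(E^*)$ and $w(|Ug|>\lambda)$ are $\lesssim\lambda^{-1}\|f\|_{L^1_w}$.

Let $F$ be a bounded subset of $\{|Ub|>\lambda\}\setminus E^*$ on which $w$ is bounded. Choose $h$ with $|h|=w\chi_F$ and $(Ub,h)=\int_F|Ub|w$. On $P$, the function $\tilde K_k*h$ vanishes unless $2^k\ge2\operatorname{diam}P$. Since $\int b_P=0$ and $\|b_P\|_1\lesssim\lambda|P|$, Lemma 2 for $\tilde K$ gives
$$w(F)\lesssim\sum_P|P|\sum_{2^k\ge2\operatorname{diam}P}\operatorname{osc}_P\tilde K_k*h\le\int_EN_*h\lesssim w(E)^{1/p}w(F)^{1/p'}.$$
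Hence $w(F)\lesssim w(E)$, as required.

*Step 2.* Step 1 with $w=1$, $r=2$, together with interpolation and duality, shows that $U$ is bounded on every $L^p$, $1<p<\infty$.

Let $B=B(x,2^l)$. The average of $|U(f\chi_{8B})|$ on $B$ is $\lesssim M_{q'}f(x)$. On $B$, the function $U(f\chi_{(8B)^c})$ differs from $\sum_{k\ge l+6}K_k*f$ by $O(M_{q'}f(x))$. Thus the sharp maximal function satisfies
$$M^\#(|Uf|)\lesssim M_{q'}f+N_*f.$$
We apply the Fefferman–Stein inequality with the weights $\min(w,j)$ and let $j\to\infty$. By Lemma 2 this proves (1) for $U$. Duality gives (2).

*Step 3.* If $w^{q'}\in A_1$, then $w^v\in A_1$ for $v$ slightly larger than $q'$. We have $w^{1-p'}=(w^v)^{1-p'/q'}$ with $v=(p'-1)q'/(p'-q')$, and $v\to q'$ as $p\to1$. So $w^{1-p'}\in A_{p'/q'}$ for $p$ near $1$. Now (2) and Step 1 give (3). ∎

## 3. Proof of Proposition 2

In this section constants depend only on $n$. Put $\sigma=w^{-1}$ and $A=[w]_{A_2}$, and assume $\|\Omega_K\|_\infty+\|T\|_{L^2\to L^2}\le1$. Lemmas 3–5 use only $\|\Omega_K\|_\infty\le1$.

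We quote two known results.

* By Hytönen and Pérez [9], for $\gamma=c_n/A$, every cube $Q$, and $v=w$ or $v=\sigma$,
$$\langle v^{1+\gamma}\rangle_Q\le(2\langle v\rangle_Q)^{1+\gamma},\qquad\int_QM(v\chi_Q)\lesssim Av(Q).\tag{3.1}$$
* Suppose that an operator $L^2\to L^2(\mathcal H)$ has norm $O(1)$, and that its kernel is $O(|x-y|^{-n})$ with gradient $O(|x-y|^{-n-1})$. Then its norm on $L^2_w$ is $O(A)$. This is the vector-valued $A_2$ theorem [7].

Put $\beta_{k,m}(x)=\beta(2^{-k}x-m)$, and let $T_{k,m}$ have the kernel
$$\beta_{k,m}(y)\big(K_k(x-y)-2^{-kn}K_k*\beta_{k,m}(x)\big).\tag{3.2}$$
This kernel is $O(2^{-kn})$ and has integral zero in each variable. It is supported in $I\times I$ for a cube $I$ of side $2^{k+2}$. Such an $I$ lies in a cube $Q$ of side $\ell(Q)=2^{k+4}$ from one of the usual $3^n$ dyadic grids shifted by thirds. We assign $(k,m)$ to one such $Q$.

Fix one of the grids; all cubes below belong to it. Let $T_Q$ be the sum of the $O(1)$ operators $T_{k,m}$ assigned to $Q$. A superscript $t$ means that the variables of the kernel are interchanged. Let $E_j$ denote averaging over cubes of side $2^j$, let $\Delta_j=E_{j-1}-E_j$, and put
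$$T_Q^J=E_{l-J}T_QE_{l-J}\quad(\ell(Q)=2^l),\qquad T_Q^\infty=T_Q.$$
Then $T^0_Q=0$ and $|T^J_Qf|\lesssim\langle|f|\rangle_Q\chi_Q$. We write $P^{(u)}$ for the $u$-th ancestor of $P$.

**Lemma 3.** *There is $\epsilon>0$ such that the following hold for $T_Q$ and for $T_Q^t$.*

*(a) For every finite family $\mathcal Q$, $\|\sum_{Q\in\mathcal Q}(T_Q-T_Q^J)f\|_2\lesssim2^{-\epsilon J}\|f\|_2$.*

*(b) For disjoint cubes $P$, $u\ge0$, $J\le\infty$, and scalar or $\mathcal H$-valued $f$,*
$$\sum_P|P|\big(\operatorname{osc}_PT^J_{P^{(u)}}f\big)^2\lesssim2^{-2\epsilon u}\|f\|_2^2.$$

*Proof.* (b) We may assume that $u$ exceeds a large integer $c=c(n)$. Let $x\in P$, $Q=P^{(u)}$ and $\ell(Q)=2^l$. By (3.2),
$$\operatorname{osc}_PT_Qf\lesssim N_{u-c}f(x)+2^{-u}MMf(x).\tag{3.3}$$
The same holds for $T_Q^t$, with $\tilde K$ in place of $K$. Lemma 1 now settles the case $J=\infty$.

If $J\le u$, the oscillation vanishes. Let $u<J<\infty$. The outer $E_{l-J}$ does not increase the oscillation on $P$. For the inner one, take $\kappa\in C_c^\infty(B(0,1))$ with $\kappa\geq0$ and $\int\kappa=1$, and write $E_jf=\kappa_{2^j}*f+d_j$. The elementary bound $\|(E_j-\kappa_{2^j}*)\Delta_i\|\lesssim2^{-|i-j|/2}$ gives $\sum_j\|d_j\|_2^2\lesssim\|f\|_2^2$ (cf. [11]). So the terms $d_j$ are handled by the case $J=\infty$.

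Finally,
$$K_k*(\omega(\kappa_r*f))(y)=\int\kappa_r(v)\,K_k*(\omega(\cdot+v)f)(y-v)\,dv.$$
For $r=2^{l-J}\le\ell(P)$, this shows that the right side of (3.3) also bounds $\operatorname{osc}_PT_Q(\kappa_r*f)$, and likewise for $T_Q^t$.

(a) Let $U_l$ be the sum of the $T_Q$ with $Q\in\mathcal Q$ and $\ell(Q)=2^l$. By cancellation, $U_l=\sum_{i,j\ge0}\Delta_{l-i}U_l\Delta_{l-j}$. Passing to $T_Q^J$ retains exactly the terms with $i,j<J$. By (b) and duality, the $(i,j)$ term has norm $\lesssim2^{-\epsilon\max(i,j)}$. By orthogonality, so does its sum over $l$. Summing over $\max(i,j)\ge J$ gives (a), with a smaller $\epsilon$. ∎

By (a) with $J=0$, the series $\sum T_{k,m}$ converges strongly on $L^2$ to an operator of norm $O(1)$. The difference $T-\sum T_{k,m}$ has the kernel
$$\sum_{k,m}2^{-kn}\beta_{k,m}(y)\,K_k*\beta_{k,m}(x),$$
so the $A_2$ theorem bounds it by $cA$. It remains to estimate $\sum_{Q\in\mathcal Q}T_Q$ uniformly over finite families $\mathcal Q$.

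Fix $1\le J<\infty$. Let $\mathfrak T$ be the least constant such that
$$\Big\|\sum_{Q\in\mathcal Q}T_Q^J\sigma\Big\|_{L^2_w}\le\mathfrak T\sigma(R)^{1/2},\qquad\Big\|\sum_{Q\in\mathcal Q}(T_Q^J)^tw\Big\|_{L^2_\sigma}\le\mathfrak Tw(R)^{1/2}$$
for all cubes $R$ and all finite families $\mathcal Q$ of subcubes of $R$. Let $\mathfrak B$ be the supremum of the $L^2_w$ norms of $\sum_{\mathcal Q}T_Q^J$ over finite families with at most $J$ different side lengths. Since $\langle|f|\rangle_Q^2w(Q)\le A\int_Q|f|^2w$,
$$\mathfrak B\lesssim JA^{1/2}.\tag{3.4}$$

**Lemma 4.** *For every finite $\mathcal Q$, the norm of $\sum_{\mathcal Q}T_Q^J$ on $L^2_w$ is $\lesssim\mathfrak B+\mathfrak T$.*

*Proof.* After splitting $\mathcal Q$ in two, we can find a grid $\mathcal R$, consisting of every $2J$-th generation, such that each $Q\in\mathcal Q$ lies in some $R\in\mathcal R$ with $\ell(Q)>2^{-J}\ell(R)$. Let $V_R$ be the sum of the corresponding $T_Q^J$, and let $W_R=\sum_{R_1\subset R}V_{R_1}$. Denote the children of $R$ in $\mathcal R$ by $R'$. The kernel of $V_R$ is constant on products of children.

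Let $f\in L^2_\sigma$ and $g\in L^2_w(\mathcal H)$. Let $f_R$ be the $\sigma$-average of $f$ and put $D^\sigma_Rf=\sum_{R'}(f_{R'}-f_R)\chi_{R'}$. Define $g_R$ and $D^w_Rg$ similarly with $w$. Put $\Phi(R)=(W_R(f_R\sigma),g_Rw)$. Computing
$$\big(W_R((f_R+D^\sigma_Rf)\sigma),(g_R+D^w_Rg)w\big)$$
in two ways, we get
$$\begin{aligned}(V_R(f\sigma),gw)={}&\Phi(R)-\sum_{R'}\Phi(R')+\big(W_R(\sigma D^\sigma_Rf),wD^w_Rg\big)\\&+f_R\,(W_R\sigma,wD^w_Rg)+g_R\cdot\int(W_R^tw)(D^\sigma_Rf)\,\sigma.\end{aligned}$$

Sum this over all $R\in\mathcal R$ up to a large side length. The terms $\Phi$ telescope to a quantity bounded by $\mathfrak T\|f\|\|g\|$. The next term is at most $(\mathfrak B+\mathfrak T)\|D^\sigma_Rf\|\|D^w_Rg\|$, because $W_R=V_R+\sum W_{R'}$ and $D^\sigma_Rf$ is constant on each $R'$. These bounds are summed by orthogonality.

For $R\subset R_1$, the function $W_{R_1}\sigma-W_R\sigma$ is constant on $R$. Hence
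$$\sum_{R\subset R_1}\|D_R^wW_R\sigma\|_{L^2_w}^2\le\|W_{R_1}\sigma\|_{L^2_w}^2\le\mathfrak T^2\sigma(R_1).$$
The Carleson embedding theorem gives $\sum_R|f_R|^2\|D_R^wW_R\sigma\|^2\le4\mathfrak T^2\|f\|^2$. This controls the terms containing $W_R\sigma$, and those containing $W_R^tw$ are symmetric. ∎

The next lemma is the source of the exponent $3/2$.

**Lemma 5.** $\mathfrak T\lesssim J^{1/2}A$.

*Proof.* By symmetry we treat only the first testing inequality. Fix a cube $R_0$ and a finite family $\mathcal Q$ of its subcubes, and set $T_Q^J=0$ for $Q\notin\mathcal Q$. Fix $g\in L^2_\sigma(\mathcal H)$.

*Step 1. Stopping cubes.* The first stopping cube is $R_0$. The successors of a stopping cube $S$ are the maximal $P\subset S$ on which one of $\sigma,w,|g|$ has average more than six times its average on $S$. They cover at most half of $S$. With sums taken over stopping cubes, (3.1) gives
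$$\sum_{S\subset I}|S|\le2|I|\quad\text{for every cube }I,\qquad\Sigma:=\sum_S\sigma(S)\lesssim A\sigma(R_0).\tag{3.5}$$

Let $\mathcal T(S)$ consist of the subcubes of $S$ contained in no successor. On these cubes and on the successors, the three averages are at most $C_1=6\cdot2^n$ times those on $S$. The same bound holds a.e. for the functions themselves on the part of $S$ outside the successors.

A *pair of $S$* is a couple $(P,Q)$, where $P$ is a successor of $S$ and $P\subsetneq Q\subset S$. Its *gap* $u$ is defined by $Q=P^{(u)}$.

For $Q\subset R_0$, the *top* $\hat Q$ is the smallest cube containing $Q$ whose side is $2^{-iJ}\ell(R_0)$ for an integer $i\ge0$. For a top $R$, let $m_R(y)$ be the number of stopping cubes $S$ with $y\in S\subset R$ and $\ell(S)>2^{-2J}\ell(R)$. Then
$$m_R\le2J,\qquad\sum_R\int m_R\,\sigma\le2\Sigma.\tag{3.6}$$
With $\epsilon$ from Lemma 3, define $\delta$ by $C_1^\delta=2^{\epsilon/2}$, and put
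$$\eta(Q,u)=\sigma\big(Q\cap\{m_{\hat Q}\ge\delta u\}\big)/\sigma(Q).$$

*Step 2. Use of cancellation.* Put $F_S=\sum_{Q\in\mathcal T(S)}T_Q^J\sigma$. Let a bar denote restriction to $S$ followed by averaging on each successor. For $v\in L^2(\mathcal H)$, Lemma 3(b) gives
$$\Big|\sum_{Q\in\mathcal T(S)}(T_Q^J(\sigma-\bar\sigma),v)\Big|\lesssim\langle\sigma\rangle_S\sum_{\text{pairs of }S}|P|\operatorname{osc}_P(T_Q^J)^tv\lesssim\langle\sigma\rangle_S|S|^{1/2}\|v\|_2.$$
Applying Lemma 3(a) to $\bar\sigma$, we conclude that
$$\|F_S\|_2^2\lesssim\langle\sigma\rangle_S^2|S|.\tag{3.7}$$

Let $\sigma_u$ be $\sigma\chi_S$ averaged on each stopping cube $P''$ lying $\lceil\delta u\rceil$ stopping generations below $S$. Then $\sigma_u\lesssim2^{\epsilon u/2}\langle\sigma\rangle_S$.

Let $Q\in\mathcal T(S)$ and $P''\subset Q$. If $\ell(P'')\le2^{-J}\ell(Q)$, then $T_Q^J$ annihilates $(\sigma-\sigma_u)\chi_{P''}$. Otherwise $m_{\hat Q}\ge\delta u$ on $P''$. Therefore $|T_Q^J(\sigma-\sigma_u)|\lesssim\eta(Q,u)\langle\sigma\rangle_Q$. Put $e(P,Q)=\operatorname{osc}_PT_Q^J\sigma_u$. For the pairs of $S$ with gap $u$, Lemma 3(b) yields
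$$\operatorname{osc}_PT_Q^J\sigma\lesssim e(P,Q)+\eta(Q,u)\langle\sigma\rangle_Q,\qquad\sum|P|e(P,Q)^2\lesssim2^{-\epsilon u}\langle\sigma\rangle_S^2|S|.\tag{3.8}$$

Now $|(F_S,g)|\le|(F_S,\bar g)|+2\sum_P\operatorname{osc}_PF_S\int_P|g|$. Summing over $S$ and using (3.7) and (3.8), we get
$$\Big|\Big(\sum_QT_Q^J\sigma,g\Big)\Big|\lesssim\int\Big(\sum_S\langle\sigma\rangle_S\chi_S+\int_0^1Y_\alpha\,d\alpha\Big)|g|,\qquad Y_\alpha=\sum_{(P,Q)\in\Pi_\alpha}\langle\sigma\rangle_Q\chi_P.$$
Here $\Pi_\alpha$ is the set of all pairs with $\eta(Q,u)>\alpha$. Expanding the square and using (3.5) gives $\|\sum_S\langle\sigma\rangle_S\chi_S\|_{L^2_w}^2\lesssim A\Sigma$. Since $\alpha^{-1/2}$ is integrable, the lemma will follow from
$$\|Y_\alpha\|_{L^2_w}^2\lesssim AJ\Sigma/\alpha.\tag{3.9}$$

*Step 3. Two packing estimates.* For $\lambda\ge1$ and a cube $I\subset R_0$, sums over pairs satisfy
$$\sum_{P\subset I,\ u\le\lambda}\langle\sigma\rangle_Qw(P)\lesssim\lambda A|I|,\tag{3.10}$$
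$$\sum_{Q\subset I,\ u\le\lambda}\langle\sigma\rangle_Qw(P)\lesssim\lambda\big(A\sigma(I)w(I)\big)^{1/2}.\tag{3.11}$$
The first follows from (3.5), since each term is $\lesssim A|P|$.

In the second, the pairs of cubes $S\subset I$ contribute $\lesssim\lambda\sum_{S\subset I}\langle\sigma\rangle_S\langle w\rangle_S|S|$. Consider those $S\subset I$ with $b/2<\langle\sigma\rangle_S\langle w\rangle_S\le b$, and let $S^*$ be the maximal ones. Their part of the last sum is at most
$$2b\sum|S^*|\lesssim\sum\big(b\,\sigma(S^*)w(S^*)\big)^{1/2}\le\big(b\,\sigma(I)w(I)\big)^{1/2},$$
and we sum this over $b=2^{-i}A$, $i\geq0$.

The remaining pairs belong to a single $S$. They contribute at most $\lambda\int_IM^d(\sigma\chi_I)w$, where $M^d$ is the dyadic maximal operator. Since $M^d:L^2_w\to L^{2,\infty}_w$ has norm at most $A^{1/2}$, (3.11) follows.

*Step 4. Proof of (3.9).* By monotone convergence we may replace $\Pi_\alpha$ by a finite subset. Let $\lambda$ range over the powers of two in $[1,2J/\delta]$. Let $\mathcal G_\lambda$ consist of the cubes $G$ with $\eta(G,\lambda)>\alpha$ that are maximal among such cubes with the same top. By (3.6),
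$$\sum_\lambda\lambda\sum_{G\in\mathcal G_\lambda}\sigma(G)\le\frac1\alpha\sum_R\sum_\lambda\lambda\,\sigma(m_R\ge\delta\lambda)\lesssim\frac\Sigma\alpha.\tag{3.12}$$

For $\pi=(P,Q)\in\Pi_\alpha$, let $\lambda(Q)$ be the largest $\lambda$ such that $Q$ lies in a cube of $\mathcal G_\lambda$ with top $\hat Q$. Call that cube $G(Q)$. Since $\eta$ is non-increasing in $u$, the gap of $\pi$ is less than $2\lambda(Q)$. Let $I(\pi)$ be the largest stopping cube $I$ with $Q\subset I\subset G(Q)$. If there is none, put $I(\pi)=G(Q)$.

For $\pi=(P,Q)$ and $\pi'=(P',Q')$ in $\Pi_\alpha$ we claim that
$$P'\subsetneq P\ \text{ and }\ \lambda(Q')>\lambda(Q)\quad\Longrightarrow\quad I(\pi')\subset P.\tag{3.13}$$
Indeed $Q'\subset P$, so the alternative is $P\subsetneq I(\pi')$. In that case $I(\pi')$ is a stopping cube, and hence it contains $Q$. Thus $Q'\subset Q\subset G(Q')$. These three cubes have the same top, which forces $\lambda(Q)\ge\lambda(Q')$, a contradiction.

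Expanding the square gives $\|Y_\alpha\|_{L^2_w}^2\le2X_1+2X_2$. Here $X_1$ is the sum of $\langle\sigma\rangle_Q\langle\sigma\rangle_{Q'}w(P')$ over $P'\subset P$, $\lambda(Q')\le\lambda(Q)$, and $X_2$ is the same sum under the hypothesis of (3.13).

Cubes with a given top have $J$ possible side lengths. So (3.10) and (3.12) give
$$X_1\lesssim A\sum_\pi\lambda(Q)\langle\sigma\rangle_Q|P|\le A\sum_Q\lambda(Q)\sigma(Q)\lesssim AJ\Sigma/\alpha.$$

For fixed $\lambda$, let $c_I$ be the sum of $\langle\sigma\rangle_Qw(P)$ over those $\pi$ with $\lambda(Q)=\lambda$ and $I(\pi)=I$. Put $Z_\lambda=\sum_Ic_I\chi_I/w(I)$. By (3.13),
$$X_2\le\sum_\lambda\int Y_\alpha Z_\lambda\,w.$$
Each $I$ that occurs is a cube of $\mathcal G_\lambda$ or a maximal stopping cube inside one. Hence (3.11) and (3.12) give
$$\|Z_\lambda\|_{L^2_w}^2\le2\sum_I\frac{c_I}{w(I)}\sum_{I'\subset I}c_{I'}\lesssim A\lambda^2\sum_{G\in\mathcal G_\lambda}\sigma(G)\lesssim A\lambda\Sigma/\alpha.$$
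Summing over $\lambda$, we obtain $X_2\lesssim\|Y_\alpha\|_{L^2_w}(AJ\Sigma/\alpha)^{1/2}$. This proves (3.9). ∎

We can now finish the proof of Proposition 2. Put $V^J=\sum_{\mathcal Q}T_Q^J$. By (3.4) and Lemmas 4 and 5, its norm on $L^2_w$ is $\lesssim JA^{1/2}+J^{1/2}A$. The same bound holds on $L^2(w^{1+\gamma})$, because $[w^{1+\gamma}]_{A_2}\lesssim A$ by (3.1). Interpolation with change of measure between this and Lemma 3(a) gives
$$\|V^{2J}-V^J\|_{L^2_w\to L^2_w}\lesssim2^{-cJ/A}\big(JA^{1/2}+J^{1/2}A\big).$$
With $J_i=2^i\lceil A\rceil$, write
$$V^\infty=V^{J_0}+\sum_{i\ge0}\big(V^{J_{i+1}}-V^{J_i}\big).\tag{3.14}$$
The norms add up to $O(A^{3/2})$. ∎

## 4. Proofs of Theorems 1 and 2

We begin with the unweighted $L^2$ estimate.

**Lemma 6.** *For $q>1$, $\|S_\psi f\|_2\le c_{n,q}(\Gamma(\psi)+\|\Omega_\psi\|_q)\|f\|_2$.*

*Proof.* We must bound $\hat\psi(t\xi)$ in $L^2(dt/t)$ for $|\xi|=1$. Put $b=\langle\theta,\xi\rangle$ and $m_b(r)=e^{-ibr}-\chi_{(0,1)}(r)$. Then
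$$\hat\psi(t\xi)-\int_{|x|<1/t}\psi=\int_{S^{n-1}}\int_0^\infty r^n\psi(r\theta)\,m_b(tr)\frac{dr}r\,d\theta.\tag{4.1}$$
Uniformly in $\tau$ and in $0<r_0<r_1<\infty$,
$$\Big|\int_{r_0}^{r_1}m_b(r)r^{i\tau}\frac{dr}r\Big|\lesssim1+\log(1/|b|).$$
The range $r<1/|b|$ is estimated trivially. After rescaling, the rest splits into integrals of $e^{i(\pm r+\tau\log r)}/r$ over subintervals of $[2^j,2^{j+1}]$, $j\geq0$. Each is $O(2^{-j/2})$ by van der Corput's lemma: use the first derivative if $|\tau|\le2^{j-1}$ and the second otherwise.

By Plancherel's theorem on the multiplicative group and Fatou's lemma, the inner integral in (4.1) has $L^2(dt/t)$ norm $\lesssim(1+\log(1/|b|))\Omega_\psi(\theta)$. Now integrate in $\theta$ and use Hölder's inequality. ∎

*Proof of Theorem 2.* The Mellin transform $F\mapsto\int F(t)t^{i\tau}dt/t$ is an isometry of $L^2(dt/t)$ onto $\mathcal H=L^2(d\tau/2\pi)$. It takes $t\mapsto\psi_t(x)$ to a kernel (1.2) with
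$$a(\theta,\tau)=\int_0^\infty r^{n-i\tau}\psi(r\theta)\frac{dr}r,\qquad\Omega_K=\Omega_\psi.$$
Suppose $\Gamma(\psi)<\infty$, and let $Tf(x)$ be the transform of $t\mapsto\psi_t*f(x)$. Then $|Tf|=S_\psi f$, and by Lemma 6 we may apply Proposition 1.

For $f\in C_c^1$, Minkowski's inequality bounds the $L^2(dt/t)$ norm of $\psi_t*f(x)-f(x)\int_{|y|<1/t}\psi$ by
$$\int\Omega_\psi(y')|y|^{-n}\,\big|f(x-y)-f(x)\chi_{\{|y|<1\}}\big|\,dy<\infty.$$
This proves the last assertion. ∎

*Proof of Theorem 1.* For large $q$, a given $w\in A_1$ satisfies $w^{q'}\in A_1$, and a given $w\in A_p$ lies in $A_{p/q'}$. So by Theorem 2, condition (2) implies (1) and the $L^p_w$ bounds.

Assume (1). Put
$$E_j=\{1/2<|x|<1:\Omega_\psi(x')>2^j\},\qquad F=\sum_{j\geq1}j^{-2}|E_j|^{-1}\chi_{E_j},$$
omitting null sets. For $0<\delta<1$, the weight $w=(MF)^\delta$ is in $A_1$ by the Coifman–Rochberg theorem, and it is bounded near $0$. (If $F=0$, then $\Omega_\psi$ is bounded.)

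Apply (1) to a compactly supported approximate identity $\kappa_r$. Fatou's lemma gives $\liminf_{r\to0}S_\psi\kappa_r(x)\ge\Omega_\psi(x')|x|^{-n}$ a.e. Consequently
$$j^{-2\delta}|E_j|^{1-\delta}\le w(E_j)\le C2^{-j}.$$
Since $\delta<1$ is arbitrary, $\Omega_\psi\in L^q$ for all $q<\infty$. The last assertion of Theorem 2 then gives $\Gamma(\psi)<\infty$. ∎

## 5. Proofs of Theorems 3 and 4

The inequality in Theorem 3 follows from Lemma 6 and Proposition 2. For the sharpness we concentrate a weight and its dual weight on two interlaced lattices.

**Lemma 7.** *Let $n\ge2$, $p\ge2$, and let $N$ be a large integer. There exist a weight $w$ with $[w]_{A_p}\lesssim N^{p-1}$, a function $f\ge0$, a set $E$, and $\Omega$ on $S^{n-1}$ with mean zero and $\|\Omega\|_\infty=1$, such that $\|f\|_{L^p_w}^p\approx Nw(E)$ and, for every $x\in E$:*

1. *$\Omega((x-y)')=1$ and $1/2<|x-y|<2^{N+2}$ whenever $f(y)\neq0$;*
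2. *$\int_{B(x,t)}f\gtrsim Nt^n$ for $n\le t\le2^N$.*

*Proof.* Let $X=\mathbf Z^n$ and $Y=X+(\frac12,\dots,\frac12)$. Put
$$v_0=\operatorname{dist}(\cdot,X)^{-n+1/N},\qquad v_1=1+N^{-1}\operatorname{dist}(\cdot,Y)^{-n+1/N},\qquad w=v_1v_0^{1-p}.$$
Then $w\lesssim v_1$ and $w^{1-p'}\le v_0$. On cubes of side at least $(100\sqrt n)^{-1}$ we have $\langle v_1\rangle\lesssim1$ and $\langle v_0\rangle\lesssim N$. A smaller cube has distance at least $1/10$ from $X$ or from $Y$, and there $w\approx v_1$ or $w\approx v_0^{1-p}$, respectively. Both $v_i$ have $A_1$ constant $O(N)$. Hence $[w]_{A_p}\lesssim N^{p-1}$.

Let $r=2^{-2nN}$, so that $\int_{|x|<r}|x|^{-n+1/N}dx\approx N$. Define
$$f=v_0\sum_{x\in X,\ |x|\le2^{N+1}}\chi_{B(x,r)},\qquad E=\bigcup_{y\in Y,\ |y|\le2^N}B(y,r).$$
Then $\|f\|^p_{L^p_w}\approx N2^{nN}$, $w(E)\approx2^{nN}$, and (2) holds.

Let $\Theta$ be the set of directions of points in the balls $B(y,2r)$ with $y\in Y$ and $|y|\le2^{N+2}$. Its measure is $\lesssim2^{nN}r^{n-1}\le2^{-nN}$. Put $\Omega=1$ on $\Theta$, and elsewhere let $\Omega$ be the constant that makes its mean zero. Then (1) holds. ∎

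The function $f$ is unbounded, but by (1) and monotone convergence it may be truncated in the lower bounds that follow.

Take $p=2$. By (1) and (2),
$$\int\frac{\Omega((x-y)')}{|x-y|^n}f(y)\,dy\gtrsim N^2\qquad(x\in E).\tag{5.1}$$
Let $\psi(x)=(2N)^{-1/2}\Omega(x')|x|^{-n}\chi_{\{1<|x|<e^{2N}\}}$. Then $\Omega_\psi=|\Omega|\le1$ and $\Gamma(\psi)=0$. For $2^{N+2}e^{-2N}<t<1/2$ and $x\in E$, the value $\psi_t*f(x)$ is $(2N)^{-1/2}$ times the integral in (5.1). Thus $S_\psi f\gtrsim N^2$ on $E$, and
$$\|S_\psi f\|_{L^2_w}\gtrsim N^{3/2}\|f\|_{L^2_w},\qquad[w]_{A_2}\lesssim N.$$
This proves Theorem 3. ∎

*Proof of Theorem 4.* By Example 1 and Lemma 6, the Calderón–Zygmund part in §3 has norm $\lesssim(\|H_\psi\|_1+\Gamma(\psi))A$.

The operators $T_Q$ depend linearly on $\psi$. The pieces $\psi^j=\psi\chi_{\{2^j\le|x|<2^{j+1}\}}$ satisfy $\sum_j\|\Omega_{\psi^j}\|_\infty\lesssim\|H_\psi\|_1$. In estimating $\sum T_Q$ we may therefore assume that $\psi=\psi^j$ and $\Omega_\psi\le1$.

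Before the Mellin transform, the values of $K_k$ are now functions supported in $2^{k-j-3}\le t\le2^{k-j}$. After splitting the side lengths into three classes, we thus have
$$\Big|\sum T_Q^Jf\Big|^2=\sum|T_Q^Jf|^2$$
pointwise for scalar $f$, and likewise for the transposes. In particular $\mathfrak B\lesssim(JA)^{1/2}$.

We use the construction in Lemma 5, with $g=0$. On a successor $P$ we have $\sup_P|F|^2\le2\langle|F|^2\rangle_P+2(\operatorname{osc}_PF)^2$ for any $F$. Therefore
$$\sum_{Q\in\mathcal T(S)}\int|T_Q^J\sigma|^2w\lesssim\langle w\rangle_S\Big(\|F_S\|_2^2+\sum_{\text{pairs of }S}|P|\big(\operatorname{osc}_PT_Q^J\sigma\big)^2\Big).$$
By (3.7) and (3.8), the sum over $S$ is
$$\lesssim A\Sigma+A\sum_{\text{pairs}}\eta(Q,u)\langle\sigma\rangle_Q|P|.$$
In the last sum, gaps $u\le\sqrt J$ contribute $\lesssim\sqrt J\,\Sigma$. By (3.6), the others contribute at most
$$J\sum_R\sigma(m_R\ge\delta\sqrt J)\lesssim\sqrt J\,\Sigma.$$
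Hence $\mathfrak T\lesssim J^{1/4}A$, and the summation (3.14) gives $O(A^{5/4})$.

Now let $n=1$, and put $a_*(\tau)=|a(1,\tau)|+|a(-1,\tau)|$. In either variable, the $\tau$-component of the kernel of $T_Q$ has derivative $\lesssim a_*(\tau)(1+|\tau|)|Q|^{-2}$. Integration by parts shows that its integral over any interval is $\lesssim a_*(\tau)/(1+|\tau|)$.

Let $\Delta_I\sigma$ be the Haar component of $\sigma$ on $I$, and let $d_I$ be its constant modulus. For $I\subset Q$ with $|I|=2^{-i}|Q|$ it follows that
$$|T_Q\Delta_I\sigma(x,\tau)|\lesssim a_*(\tau)\min\Big(\frac{1+|\tau|}{2^i},\frac{2^i}{1+|\tau|}\Big)\frac{d_I|I|}{|Q|}.$$
Apply Schwarz's inequality in $i$ and in $I$, and integrate in $\tau$. We obtain numbers $c_i\ge0$, independent of $Q$, with $\sum c_i\lesssim1$ and
$$\int|T_Q^J\sigma|^2w\lesssim A\sum_ic_i\sum_{I\subset Q,\ |I|=2^{-i}|Q|}\frac{d_I^2|I|}{\langle\sigma\rangle_I}.$$
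The function $\Psi(x)=x\log x$ satisfies $\Psi(x+d)+\Psi(x-d)-2\Psi(x)\ge d^2/x$ for $0\le d\le x$. Telescoping, and then using (3.1) with $\log y\le y^\gamma/\gamma$, we get
$$\sum_{I\subset R_0}\frac{d_I^2|I|}{\langle\sigma\rangle_I}\le2\int_{R_0}\sigma\log\frac\sigma{\langle\sigma\rangle_{R_0}}\lesssim A\sigma(R_0).$$
So $\mathfrak T\lesssim A$, and (3.14) gives $O(A)$.

The sharpness is shown by the usual power weights. Take $\psi=\chi_{[-1,0]}-\chi_{[0,1]}$, $w=|x|^{1-\epsilon}$ and $f=x^{\epsilon-1}\chi_{(0,1)}$. Then $[w]_{A_2}\approx1/\epsilon$ and $S_\psi f(x)\gtrsim\epsilon^{-1}f(-x)$. ∎

## 6. Applications

We first consider Marcinkiewicz integrals, allowing a radial factor with no smoothness.

**Corollary 1.** *Let $\psi(x)=|x|^{-n}b(|x|)\Omega(x')$, where $b\in L^1(dr/r)\cap L^2(dr/r)$ and $\Omega\in L^q(S^{n-1})$, $1<q<\infty$, has mean zero. Then (1)–(3) of Theorem 2 hold. If $b(r)=r^\epsilon\chi_{(0,1]}(r)$ with $\epsilon>0$ and $\Omega\in L^\infty$, then the norm of $S_\psi$ on $L^2_w$ is at most $c_{n,\epsilon}\|\Omega\|_\infty[w]_{A_2}^{5/4}$.*

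*Proof.* Here $\Gamma(\psi)=0$ and $\Omega_\psi=\|b\|_{L^2(dr/r)}|\Omega|$. Apply Theorems 2 and 4. ∎

**Remark.** For smooth kernels the sharp exponent of $[w]_{A_p}$ is $\max(\frac12,\frac1{p-1})$, by [13]. This does not extend to the kernels in (1.1) when $n\geq2$. Take $\psi=\Omega(x')\chi_{\{|x|<1\}}$ with $\Omega$ from Lemma 7. Then $S_\psi f\gtrsim N^{3/2}$ on $E$, so the norm on $L^p_w$ is at least
$$cN^{3/2-1/p}\gtrsim[w]_{A_p}^{(3/2-1/p)/(p-1)}.$$
This exponent is larger than the smooth one for $2<p<2+\sqrt2$.

Finally, let $T_\Omega f=\mathrm{p.v.}\,\Omega(x')|x|^{-n}*f$, where $\Omega\in L^\infty(S^{n-1})$ has mean zero and $n\ge2$.

**Corollary 2.** *We have*
$$\|T_\Omega f\|_{L^2_w}\le c_n\|\Omega\|_\infty[w]_{A_2}^{3/2}\|f\|_{L^2_w},$$
*and $[w]_{A_2}^{3/2}$ cannot be replaced by $o([w]_{A_2}^{3/2})$, even in the corresponding weak type inequality. In particular, the linear bound conjectured in [10] is false.*

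*Proof.* The bound $\|T_\Omega\|_{L^2\to L^2}\lesssim\|\Omega\|_\infty$ is classical. So Proposition 2 applies, with $\nu$ the point mass at $0$. The sharpness follows from Lemma 7 and (5.1). ∎

## References

1. J. M. Conde-Alonso, A. Culiuc, F. Di Plinio and Y. Ou, *A sparse domination principle for rough singular integrals*, Anal. PDE 10 (2017).
2. J. Duoandikoetxea, *Sharp $L^p$ boundedness for a class of square functions*, Rev. Mat. Complut. 26 (2013).
3. J. Duoandikoetxea and E. Seijo, *Weighted inequalities for rough square functions through extrapolation*, Studia Math. 149 (2002).
4. D. Fan and S. Sato, *Weak type $(1,1)$ estimates for Marcinkiewicz integrals with rough kernels*, Tohoku Math. J. 53 (2001).
5. D. Fan and S. Sato, *Remarks on Littlewood–Paley functions and singular integrals*, J. Math. Soc. Japan 54 (2002).
6. D. Fan and S. Sato, *Weighted weak type $(1,1)$ estimates for singular integrals and Littlewood–Paley functions*, Studia Math. 163 (2004).
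7. T. Hänninen and T. Hytönen, *The $A_2$ theorem and the local oscillation decomposition for Banach space valued functions*, J. Operator Theory 72 (2014).
8. G. Hu and M. Qu, *Weighted $L^p$ bounds for the Marcinkiewicz integral*, arXiv:1602.00549.
9. T. Hytönen and C. Pérez, *Sharp weighted bounds involving $A_\infty$*, Anal. PDE 6 (2013).
10. T. Hytönen, L. Roncal and O. Tapiola, *Quantitative weighted estimates for rough homogeneous singular integrals*, Israel J. Math. 218 (2017).
11. R. L. Jones, A. Seeger and J. Wright, *Strong variational and jump inequalities in harmonic analysis*, Trans. Amer. Math. Soc. 360 (2008).
12. M. Lacey, S. Petermichl and M. C. Reguera, *Sharp $A_2$ inequality for Haar shift operators*, Math. Ann. 348 (2010).
13. A. K. Lerner, *Sharp weighted norm inequalities for Littlewood–Paley operators and singular integrals*, Adv. Math. 226 (2011).
14. A. K. Lerner, *A note on weighted bounds for rough singular integrals*, arXiv:1709.08261.
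15. A. K. Lerner and S. Ombrosi, *Some remarks on the pointwise sparse domination*, J. Geom. Anal. 30 (2020).
16. F. Nazarov, S. Treil and A. Volberg, *Two weight inequalities for individual Haar multipliers and other well localized operators*, Math. Res. Lett. 15 (2008).
17. S. Sato, *Remarks on square functions in the Littlewood–Paley theory*, Bull. Austral. Math. Soc. 58 (1998); arXiv:math/9809046.
18. S. Sato, *Estimates for Littlewood–Paley functions and extrapolation*, Integral Equations Operator Theory 62 (2008).
19. A. Seeger, *Singular integral operators with rough convolution kernels*, J. Amer. Math. Soc. 9 (1996).
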